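\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\PG}{\mathcal{P}}
\newcommand{\MG}{\widetilde{\mathcal{P}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\sd}{\operatorname{sd}}

\title{Pachner graphs determine manifolds and their homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Pachner graph of a closed PL manifold records its simplicial triangulations and the bistellar moves between them. We prove that, in every dimension $d\ge2$, this unlabelled graph determines the manifold and has no non-trivial automorphisms. When triangulations are taken up to isotopy, the automorphism group of the graph is the mapping class group. This is a theorem of Ivanov type for all closed connected PL manifolds.
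\end{abstract}
\maketitle

\section{Introduction}

The \emph{flip graph} of a punctured surface has the isotopy classes of ideal triangulations as its nodes, and the diagonal flips as its edges. Apart from a few small cases, it determines the surface, and its automorphism group is the extended mapping class group \cite{KP,AKP}. This is one of many descendants of Ivanov's theorem on the curve complex \cite{Iv97}. Ivanov's metaconjecture \cite{Iv06} predicts the same behaviour for every sufficiently rich object attached to a surface, and Brendle and Margalit have suggested extending it to other spaces (see \cite{BM}).

In higher dimensions such theorems are known for special manifolds, for instance for the sphere complex of a connected sum of copies of $S^1\times S^2$ \cite{AS}. There is however a candidate which exists for every closed PL manifold. By Pachner's theorem \cite{Pa}, the triangulations of $M$ and the bistellar moves between them form a connected, locally finite graph. Graphs of this kind are a standard tool in computational topology \cite{Bu}, and experiments suggest that their shape reflects the geometry of $M$ \cite{CHHH}. Does the graph determine $M$? Do all its symmetries come from homeomorphisms?

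We answer both questions for simplicial triangulations. To our knowledge they had not been settled in any dimension $d\ge3$. The results for surfaces quoted above fix the vertex set and allow non-simplicial triangulations, so they do not cover our case $d=2$ either.

The strategy comes from the proof by Barbensi and Celoria \cite{BC} that the graph of Reidemeister moves on spherical diagrams determines a knot up to mirroring. They first show that the graph recognises the type of each move. They then load a diagram with curls until it is \emph{sparse}, so that its regions can be told apart by their sizes, and recover its dual graph and a rotation system by following moves. We replace curls by subdivisions of facets, and sizes of regions by degrees of vertices. Their first step rests on a classification of triangles, which is unavailable here: in odd dimensions our graphs are bipartite. We use instead the fact that subdividing a facet creates more facets than any other move.

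In Section \ref{s:graphs} we define the Pachner graph $\PG(M)$, whose nodes are triangulations up to isomorphism, and the marked Pachner graph $\MG(M)$, whose nodes are triangulations up to isotopy. Section \ref{s:local} constructs triangulations without accidental symmetries, and uses them to show that both graphs detect the types of the moves (Theorem \ref{t:types}). Section \ref{s:global} contains a principle for passing from sparse triangulations to arbitrary ones. In Section \ref{s:complete} we prove the first main result.

\begin{thm}\label{t:main}
Let $M$ and $N$ be closed connected PL manifolds of dimension at least two. If $\varphi\colon\PG(M)\to\PG(N)$ is an isomorphism of graphs, then $M$ and $N$ are PL homeomorphic, and $\varphi(T)\cong T$ for every triangulation $T$.
\end{thm}

So $\PG(M)$ is a complete PL invariant, and every single triangulation is determined by its position in the graph. Once the dimension is given, a finite ball suffices (Corollary \ref{c:ball}). Since the PL and smooth classifications agree in dimension four, the Pachner graph distinguishes all exotic pairs of closed $4$-manifolds.

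Section \ref{s:marked} is devoted to the marked graph, and ends with some questions.

\begin{thm}\label{t:marked}
For $M$ and $N$ as above, every isomorphism $\MG(M)\to\MG(N)$ is induced by a PL homeomorphism $M\to N$, unique up to PL isotopy. In particular $\operatorname{Aut}\MG(M)$ is the PL mapping class group of $M$.
\end{thm}

Neither theorem has exceptional cases. Our proofs do use that triangulations are simplicial complexes, and they do not apply to the generalised triangulations of \cite{Bu,CHHH} (see Question \ref{q:general}).

\section{The graphs}\label{s:graphs}

Unless stated otherwise, manifolds are closed, connected, PL, and of dimension $d\ge2$. They need not be orientable. Homeomorphisms and isotopies are PL, and $\Mod(M)$ is the group of all self-homeomorphisms of $M$ up to isotopy. We use \cite{RS} for basic PL topology.

A \emph{triangulation} of $M$ is a finite simplicial complex homeomorphic to $M$. We identify faces with their vertex sets. Faces of dimension $d$ and $d-1$ are \emph{facets} and \emph{ridges}, and $n(T)$ is the number of facets of $T$. Two facets are \emph{adjacent} if they share a ridge, and their two remaining vertices are then their \emph{apexes}. A facet $\sigma$ has $d+1$ distinct neighbours: for $a\in\sigma$, we write $\sigma_a$ for the one which does not contain $a$. Any two facets are joined by a sequence of adjacent ones. If both contain a vertex $v$, the sequence can be chosen among the facets containing $v$.

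The \emph{degree} of a vertex is the number of edges containing it. A \emph{leaf} is a vertex of the least possible degree, $d+1$.

Suppose that a face $\alpha$ of $T$ has link $\partial\beta$, where $\beta$ is an $i$-simplex which is not in $T$. The \emph{Pachner move of type $i$} replaces $\alpha*\partial\beta$ by $\partial\alpha*\beta$. It destroys exactly the faces containing $\alpha$, among them $i+1$ facets, and creates $d+1-i$ facets. Its inverse has type $d-i$. Any two triangulations of $M$ are related by such moves and an isomorphism \cite[Theorem 5.5]{Pa}; see also \cite[Theorem 5.9]{Li}.

A move of type $1$ is a \emph{flip}. It is available at any two adjacent facets whose apexes are not joined by an edge.

A move of type $0$ is a \emph{stacking}. It adds a vertex $u$ inside a facet $\sigma$, and replaces $\sigma$ by its \emph{children} $\sigma^a=(\sigma\setminus\{a\})\cup\{u\}$, for $a\in\sigma$. We denote the result by $T+\sigma$. An \emph{extension} of $T$ is the result of finitely many stackings, possibly none. A \emph{chain} is a sequence of stackings in which each facet is a child of the previous one.

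We will use the following facts repeatedly.
\begin{enumerate}
\item[(P1)] A move of type $i$ changes $n(T)$ by $d-2i$, and changes the degree of each surviving vertex by at most one. Only stackings increase the number of vertices.
\item[(P2)] If a facet $\tau$ survives a move from $T$ to $T'$, then the same move takes $T+\tau$ to $T'+\tau$.
\item[(P3)] Unless $T$ is the boundary $\partial\Delta$ of a $(d+1)$-simplex, no two leaves are adjacent, and each leaf $u$ can be removed by a move of type $d$. We denote the result by $T-u$.
\end{enumerate}
For (P2), note that $\tau$ does not contain $\alpha$. For (P3), the link of a leaf is the boundary of a $d$-simplex $\beta$. If $\beta$ contains another leaf, then $\beta$ is a face of $T$, and if $\beta$ is a face of $T$, then $T=\partial\Delta$.

A \emph{marking} of $T$ is a homeomorphism $h\colon|T|\to M$. Two marked triangulations are \emph{equivalent} if there is a simplicial isomorphism between them which matches the markings up to isotopy. A move changes $T$ only inside a ball. By the Alexander trick it therefore carries markings to markings, uniquely up to isotopy, and (P2) holds with markings too.

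\begin{defi}
The \emph{Pachner graph} $\PG(M)$ has a node for each isomorphism class of triangulations of $M$. The \emph{marked Pachner graph} $\MG(M)$ has a node for each equivalence class of marked triangulations. In both, two distinct nodes are joined by one edge if they are related by a Pachner move.
\end{defi}

The graphs carry no labels, loops or multiple edges. A homeomorphism $M\to N$ induces an isomorphism $\MG(M)\to\MG(N)$ by composition with the markings.

We write $\G(M)$ for either graph. The notation $T\equiv T'$ means that $T$ and $T'$ represent the same node, while $T\cong T'$ only says that the complexes are isomorphic. A node $T'\equiv T+\sigma$ is an \emph{upper neighbour} of $T$, and $T$ is a \emph{lower neighbour} of $T'$.

\section{Local properties}\label{s:local}

Different moves on a triangulation may have isomorphic results. We first develop some ways of ruling this out.

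A vertex $v$ of $T$ is \emph{$g$-labelled} if its degree is greater than $d+1+g$, and differs by more than $g$ from the degree of every other vertex. By (P1), it is still $(g-2)$-labelled after one move. Moreover, if two triangulations are each obtained from $T$ by at most $g/2$ moves, then every isomorphism between them fixes $v$.

A \emph{frame} of $T$ is a set of vertices which contains two adjacent facets of some triangulation $T_0$ having $T$ as an extension. A frame of $T$ is also a frame of every extension of $T$.

\begin{lemma}\label{l:frame}
Let $Y_1,Y_2$ be extensions of $T$. If an isomorphism $\psi\colon Y_1\to Y_2$ fixes a frame of $T$ pointwise, then it fixes every vertex of $T$.
\end{lemma}
\begin{proof}
We may assume that the frame is $K=\sigma\cup\tau$, with $\sigma,\tau$ adjacent in $T_0$. Define the \emph{core} of a triangulation containing the vertices of $K$ by removing leaves outside $K$ for as long as possible. Since $|K|=d+2$, a triangulation with a vertex outside $K$ is not $\partial\Delta$. By (P3), any two leaves outside $K$ can thus be removed in either order, with the same result. The diamond lemma shows that the core is well defined.

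Hence $T_0$, $T$, $Y_1$ and $Y_2$ have the same core $C$, which has $\sigma$ as a facet, and $\psi$ restricts to an automorphism of $C$. An automorphism which fixes a facet pointwise does the same to its neighbours. So $\psi$ is the identity on $C$.

Now follow a sequence of stackings from $C$ to $T$. Suppose that $\psi$ fixes the vertices of an intermediate triangulation $C'$, and that the next one is $C'+\rho$, with new vertex $u$. Any later vertex lies inside a facet of $C'+\rho$, and its neighbours in $C'+\rho$ belong to that facet. So, in both $Y_1$ and $Y_2$, the only vertex outside $C'$ which is adjacent to all of $\rho$ is $u$. Thus $\psi(u)=u$, and we conclude by induction.
\end{proof}

\begin{defi}
A triangulation $X$ is \emph{pinned} if every isomorphism between extensions of $X$ by one or two stackings fixes all vertices of $X$. It is \emph{stable} if it is pinned, and remains so after any chain.
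\end{defi}

If $X$ is pinned, two such extensions can be isomorphic only if the same facets of $X$ have been stacked in both. In particular $X$ has $n(X)$ distinct upper neighbours. It also has no non-trivial automorphism, since this would extend to a stacking. By Lemma \ref{l:frame}, a triangulation with a frame of $4$-labelled vertices is pinned.

The next construction takes the place of the rows of curls in \cite{BC}. Let $\gamma$ be a proper subset of a facet $\sigma$, possibly empty, and order $\sigma\setminus\gamma$ arbitrarily from oldest to youngest. \emph{Winding around $\gamma$} is the chain which starts at $\sigma$, and always passes to the child omitting the oldest vertex outside $\gamma$. Winding for $L$ steps raises the degree of each vertex of $\gamma$ by $L$. Every other vertex, old or new, gains at most $d+1$ neighbours.

A \emph{comb} of length $L$ at a vertex $v$ is obtained by winding $L$ steps around $\{v\}$ and, after each step, also stacking one child which contains $v$ and is not used by the winding. Such a child exists because $d\ge2$. The comb gives $v$ exactly $2L$ new neighbours, of which $L$ are leaves. Every other vertex, old or new, gains at most $2d+1$ neighbours.

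\begin{lemma}\label{l:stable}
Let $K$ be a frame of $T$. Attach in turn a comb of length $L_v$ at each $v\in K$, starting from any facet containing $v$. If the numbers $L_v$ are sufficiently large and far apart, then the result $X$ is stable, and the vertices of $K$ are $6$-labelled in $X$.
\end{lemma}
\begin{proof}
Let $w(x)$ be the number of leaves adjacent to $x$. In $X$, the vertices outside $K$ have degree $O(1)$, while for $v\in K$
$$\deg v=2L_v+O(1),\qquad w(v)=L_v+O(1).$$
The constants depend only on $T$. We can therefore arrange that each $v\in K$ is $6$-labelled, and that $w(v)$ exceeds $6$ and differs by more than $6$ from the value of $w$ at any other vertex.

By (P3), a chain of any length creates one leaf and destroys at most one. So it changes $w$ by at most one at the old vertices, and its new vertices have $w\le1$. A single stacking is also a chain. Hence, if $X'$ is obtained from $X$ by a chain, every isomorphism between extensions of $X'$ by one or two stackings fixes $K$ pointwise. Lemma \ref{l:frame} shows that $X'$ is pinned.
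\end{proof}

\begin{defi}
A triangulation is \emph{$g$-sparse} if it has a frame $K$ with $|K|\le d+3$, whose vertices are $g$-labelled and have larger degree than all vertices outside $K$. It is \emph{sparse} if it is $100d^3$-sparse.
\end{defi}

A stacking takes a $g$-sparse triangulation to a $(g-2)$-sparse one, and $4$-sparse triangulations are pinned.

\begin{lemma}\label{l:sparse}
For every $g$ and every facet $\sigma$ of $T$, some chain starting at $\sigma$ makes $T$ into a $g$-sparse triangulation, with a frame of $d+2$ vertices.
\end{lemma}
\begin{proof}
Choose $a_1\in\sigma$ and wind $L$ steps around $\{a_1\}$. Choose another vertex $a_2$ of the current facet and wind $L$ steps around $\{a_1,a_2\}$. Call the current facet $\{a_1,\dots,a_{d+1}\}$, stack it with a new vertex $a_{d+2}$, and pass to the child omitting $a_1$. Wind $3L$ steps around $\{a_3,\dots,a_{d+2}\}$, and then $L$ steps around each of $\{a_4,\dots,a_{d+2}\},\dots,\{a_{d+2}\}$.

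The vertices $a_j$ form a frame. Up to errors independent of $L$, their degrees are $2L,L,3L,4L,\dots,(d+2)L$, and all other degrees are bounded. Take $L$ large.
\end{proof}

\begin{lemma}\label{l:decorate}
Let $X$ be $g$-sparse, with $g\ge50d^3$. Let $A$ be a set of at most $d+4$ vertices, and $\mathcal A$ a set of facets, such that each vertex of $A$ lies in a facet outside $\mathcal A$. Then there is a sequence of stackings which avoids $\mathcal A$, passes only through pinned triangulations, and makes every vertex of $A$ $8$-labelled.
\end{lemma}
\begin{proof}
Let $K$ be the frame. Choose $D\ge d+1$ such that the degrees outside $K$ are at most $D$ and those in $K$ exceed $D+g$. Put $E=(d+4)(d+1)$. For $j=1,2,\dots$, wind around the $j$-th vertex of $A\setminus K$ until its degree is $D+j(E+9)$. Each winding can start outside $\mathcal A$, since a vertex of a stacked facet lies in one of its children.

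Each vertex gains at most $E$ neighbours from the windings around other vertices. Since $(d+5)(E+9)+8\le50d^3$, the vertices of $K$ stay $8$-labelled throughout. At the end so are those of $A\setminus K$.
\end{proof}

We can now show that the graphs know which move each edge represents.

\begin{thm}\label{t:types}
Let $\varphi\colon\G(M)\to\G(N)$ be an isomorphism. Then $\dim M=\dim N$, and $n(\varphi(T))=n(T)$ for every $T$. Consequently $\varphi$ preserves the type of every move between distinct nodes.
\end{thm}
\begin{proof}
Let $d=\dim M$ and $e=\dim N$. Replacing $\varphi$ by its inverse if necessary, assume that $e\le d$. Call a stacking from $T$ to $T+\sigma$ \emph{bad} if $\varphi(T+\sigma)$ is not an upper neighbour of $\varphi(T)$.

We claim that if $T$ and $T+\sigma$ are pinned, and the stacking of $\sigma$ is bad, then so is the stacking of some child of $\sigma$. Represent $\varphi(T)$ and $\varphi(T+\sigma)$ by triangulations $S$ and $S'$ related by a move. This move is not a stacking, so it creates at most $e\le d$ facets.

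Suppose that none of the $d+1$ children is bad. Stacking them gives $d+1$ distinct nodes, whose images are stackings of $S'$ at $d+1$ distinct facets. One of these facets, say $\tau$, is also a facet of $S$. Let $\rho$ be the child with $\varphi(T+\sigma+\rho)\equiv S'+\tau$. By (P2), the node $S+\tau$ is within distance one of both $S$ and $S'+\tau$. So its preimage is within distance one of both $T$ and $T+\sigma+\rho$.

Counting vertices, this preimage is $T+\sigma'$ for some facet $\sigma'$, and $T+\sigma+\rho$ is isomorphic to a stacking of it. Since $T$ is pinned, $\sigma'=\sigma$. Hence $S'\equiv S+\tau$, contradicting the badness of $\sigma$. The claim follows.

Let $X$ be stable. If some stacking of $X$ were bad, the claim would produce an infinite chain $X=X_0,X_1,X_2,\dots$ of bad stackings. Each $X_k$ is pinned, so its valence is at least $n(X_k)$, which tends to infinity. On the other hand, the number of vertices of $\varphi(X_k)$ never increases, so these nodes have bounded valence. This is a contradiction.

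Thus the $n(X)$ upper neighbours of $X$ go to upper neighbours of $\varphi(X)$, and $n(X)\le n(\varphi(X))$. By Lemma \ref{l:stable}, any $T$ has stable extensions $X$ by arbitrarily large numbers $k$ of stackings. By (P1),
$$n(T)+dk=n(X)\le n(\varphi(X))\le n(\varphi(T))+ek.$$
Letting $k$ grow we obtain $e=d$, and then $n(T)\le n(\varphi(T))$. As the dimensions are equal, the same argument applies to $\varphi^{-1}$ and gives the opposite inequality. Finally, the type of a move is determined by the change in $n$.
\end{proof}

\section{Global properties}\label{s:global}

We need Pachner's theorem in a form which keeps track of markings. This form is folklore, and we derive it from Casali's relative version \cite{Ca} (see also \cite[Section 2]{JV}): PL homeomorphic triangulated manifolds which coincide on the boundary are related by Pachner moves, and these moves leave the boundary untouched. We only use the case of a triangulated ball and the cone on its boundary.

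\begin{prop}\label{p:connected}
The graph $\MG(M)$ is connected.
\end{prop}
\begin{proof}
Write $\sd$ for barycentric subdivision, and let subdivisions inherit markings. Suppose first that $U$ and $U'$ are triangulations of the same polyhedron which differ only in the interior of a $d$-ball $B$, a subcomplex of both. Passing through the cone on $\sd\partial B$, we can turn $\sd U|_B$ into $\sd U'|_B$ by moves. These moves remain legal in the whole manifold, because $\sd\partial B$ is a full subcomplex of the exterior of $B$. By the Alexander trick, $\sd U$ and $\sd U'$ lie in the same component of $\MG(M)$.

Now let $T'$ be a subdivision of $T$, and list the simplices $\alpha_1,\dots,\alpha_m$ of $T$ in order of dimension. Let $U_j$ agree with $T'$ on $\alpha_1,\dots,\alpha_j$, and subdivide each later simplex as the cone on its subdivided boundary. Then $U_0=\sd T$ and $U_m=T'$, and $U_{j-1}$ differs from $U_j$ only in the interior of the star of $\alpha_j$ in $T$. So $\sd^2T$ and $\sd T'$ lie in the same component.

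Any two marked triangulations have equivalent subdivisions. Hence all marked second barycentric subdivisions lie in one component. By Pachner's theorem, every node is connected to one of them.
\end{proof}

The following principle reduces statements about all nodes to statements about sparse ones.

\begin{prop}\label{p:descent}
Let $\mathcal S$ be a set of nodes of $\G(M)$ containing all sparse nodes. Suppose that no node of $\mathcal S$ has exactly one lower neighbour outside $\mathcal S$. Then $\mathcal S$ contains every node.
\end{prop}
\begin{proof}
Let $\varepsilon\in\{0,1\}$ have the parity of $d$. A \emph{tail} $H$ at a facet $\sigma$ is an infinite winding, starting at $\sigma$, around a set $\gamma\subset\sigma$ with $\varepsilon$ elements. Let $H_k$ denote its first $k$ steps. We extend the notation $+$ to chains.

\smallskip
\emph{Step 1. Let $H$ be a tail at a facet $\sigma$ of $T$, and $c$ a chain, possibly empty, starting at another facet $\sigma'$. Then $T+c+H_k\in\mathcal S$ for all large $k$.}

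We use induction on the number of vertices of $T$. By Lemma \ref{l:sparse}, we can prolong $c$ to a chain $\hat c$ such that $T+\hat c$ is $(100d^3+d+1)$-sparse, with a frame $K$ of $d+2$ vertices. For large $k$ the triangulation $T+\hat c+H_k$ is then sparse, with frame $K\cup\gamma$. So the assertion holds for $\hat c$, and it suffices to deduce it for a chain $c$ from its validity for a chain $c'$ with one more step.

The leaves of $T+c'+H_k$ are the last vertex of $c'$, the last vertex of $H_k$, and the leaves $u$ of $T$ outside $\sigma\cup\sigma'$. If such a $u$ exists, then $T\ne\partial\Delta$. The lower neighbours are therefore
$$T+c+H_k,\qquad T+c'+H_{k-1},\qquad (T-u)+c'+H_k.$$
For large $k$, the second is in $\mathcal S$ by assumption, and those of the third kind are in $\mathcal S$ by induction. So the first is in $\mathcal S$ as well.

\smallskip
\emph{Step 2. For every $T$, every tail $H$ and every $k\ge0$, we have $T+H_k\in\mathcal S$.}

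Again we use induction on the number of vertices of $T$. Step 1 covers large $k$, so it is enough to pass from $Z=T+H_{k+1}$ to $T+H_k$. The other lower neighbours of $Z$ have the form $Z-u$, where $u$ is a leaf of $T$ outside $\sigma$. If $T\ne\partial\Delta$, then $Z-u=(T-u)+H_{k+1}$ is in $\mathcal S$ by induction, and we are done.

If $T=\partial\Delta$, put $m=d+2-\varepsilon$. Then $Z$ is the boundary of a ball formed by $(d+1)$-simplices
$$D_j=\gamma\cup\{x_j,\dots,x_{j+m-1}\},\qquad 0\le j\le k+1,$$
and $u=x_0$. The shift $x_j\mapsto x_{j+1}$ gives an isomorphism from $T+H_k$ to $Z-u$. Since $m$ is even, the displayed orderings orient the $D_j$ coherently, so the shift preserves orientation. An orientation-preserving homeomorphism of a sphere is isotopic to the identity. Hence $T+H_k\equiv Z-u$ in either graph. This node is the only lower neighbour of $Z$, so it belongs to $\mathcal S$.

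\smallskip
The case $k=0$ of Step 2 is the proposition.
\end{proof}

\section{Completeness of the Pachner graph}\label{s:complete}

In this section we prove the following statement, which contains Theorem \ref{t:main}.

\begin{thm*}
If $\varphi\colon\G(M)\to\G(N)$ is an isomorphism, then $\varphi(T)\cong T$ for every $T$.
\end{thm*}

The proof is divided into four propositions. Say that $(X,Y)$ is a \emph{matched pair} if $X$ is pinned and $Y\equiv\varphi(X)$. By Theorem \ref{t:types}, $\varphi$ matches the $n(X)$ upper neighbours of $X$ with those of $Y$, and $n(Y)=n(X)$. So there is a unique bijection $\rho\mapsto\rho^*$ from the facets of $X$ to those of $Y$ such that
$$\varphi(X+\rho)\equiv Y+\rho^*.$$
We first show that these bijections are compatible with moves.

\begin{prop}\label{p:stack}
If $(X,Y)$ is matched and $X+\sigma$ is pinned, then $(X+\sigma,Y+\sigma^*)$ is matched, and the two bijections agree on the common facets. In particular, children of $\sigma$ correspond to children of $\sigma^*$.
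\end{prop}
\begin{proof}
Let $\rho\ne\sigma$ be a facet of $X$. The node $Y+\sigma^*+\rho^*$ is an upper neighbour of both $Y+\sigma^*$ and $Y+\rho^*$. So its preimage is $X+\sigma+\rho_1\equiv X+\rho+\rho_2$ for some $\rho_1,\rho_2$. As $X$ is pinned, $\rho_1=\rho$.
\end{proof}

\begin{prop}\label{p:flip}
Let $(X,Y)$ be matched. Let $\sigma,\tau$ be adjacent facets of $X$ with non-adjacent apexes, and suppose that all vertices of $\sigma\cup\tau$ are $6$-labelled. Then $\sigma^*,\tau^*$ are adjacent facets with non-adjacent apexes. Flipping both pairs gives a matched pair $(X',Y')$, and the two bijections agree on the common facets.
\end{prop}
\begin{proof}
Let $\alpha=\sigma\cap\tau$, and let $s,t$ be the apexes. The set $\sigma\cup\tau$ is a frame of $X'$ with $4$-labelled vertices, so $X'$ is pinned. Also $X'\not\cong X$, since an isomorphism would fix $s$ and $t$. By Theorem \ref{t:types}, $\varphi(X')$ is represented by some flip $Y'$ of $Y$.

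Let $\rho$ be a facet of $X$ such that $\rho^*$ survives this flip. Then $Y'+\rho^*\equiv\varphi(X'+\rho')$ for some facet $\rho'$ of $X'$. By (P2), $Y'+\rho^*$ is a flip of $Y+\rho^*$. So Theorem \ref{t:types} gives $X'+\rho'\cong W$, where $W$ is either $X+\rho$ or a flip of it.

This isomorphism fixes the labelled vertices of $\sigma\cup\tau$. Hence $W$ contains the edge $st$ and does not contain $\alpha$, whereas the opposite holds for $X+\rho$. A flip destroys just one ridge and creates just one edge. So $W$ is the flip of $X+\rho$ at $\alpha$, and its apexes are $s$ and $t$. It follows that $\rho\ne\sigma,\tau$ and $W=X'+\rho$. Since $X'$ is pinned, $\rho'=\rho$.

We have shown that $\sigma^*$ and $\tau^*$ do not survive, so they are the two facets flipped in $Y$. The equality $\rho'=\rho$ is the agreement of the bijections.
\end{proof}

Next we recover a sparse triangulation from the graph. Adjacency of facets does not suffice for this. It determines polytopal and, more generally, shellable spheres \cite{BlM,Ya}, but not arbitrary manifolds \cite{CD}. We must also recover the gluing maps, which play the role of the rotation system in \cite{BC}.

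\begin{prop}\label{p:sparse}
If $X$ is sparse, then $\varphi(X)\cong X$.
\end{prop}
\begin{proof}
\emph{Step 1. If $(X,Y)$ is matched and $X$ is $(50d^3+2)$-sparse, then adjacent facets $\sigma,\tau$ have adjacent images.}

Stack $\sigma$, and let $\sigma'$ be the child adjacent to $\tau$. The apexes of $\sigma'$ and $\tau$ are not adjacent. Apply Lemma \ref{l:decorate} with $A=\sigma'\cup\tau$ and $\mathcal A=\{\sigma',\tau\}$, which is possible since every vertex lies in at least three facets. Perform the corresponding stackings on $Y$. By Proposition \ref{p:stack} the images of $\sigma'$ and $\tau$ do not change, and by Proposition \ref{p:flip} they are adjacent. So $\tau^*$ is adjacent to a child of $\sigma^*$, and hence to $\sigma^*$.

\smallskip
Every facet has exactly $d+1$ neighbours. So for such a pair there are bijections $\iota_\sigma\colon\sigma\to\sigma^*$ defined by
$$(\sigma_a)^*=(\sigma^*)_{\iota_\sigma(a)}.$$
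Suppose that Step 1 applies to both $X$ and $X+\rho$. The only child of $\rho$ adjacent to $\rho_a$ is $\rho^a$, so $(\rho^a)^*=(\rho^*)^{\iota_\rho(a)}$. The neighbour of $\rho^a$ omitting a vertex $b\in\rho\setminus\{a\}$ is $\rho^b$. These two observations give:
\begin{enumerate}
\item[(i)] stacking $\rho$ does not change $\iota_\sigma$ for $\sigma\ne\rho$;
\item[(ii)] $\iota_{\rho^a}$ agrees with $\iota_\rho$ on $\rho\setminus\{a\}$.
\end{enumerate}

\smallskip
\emph{Step 2. If $X$ is sparse, $\sigma,\tau$ are adjacent and $a\in\sigma\cap\tau$, then $\iota_\sigma(a)=\iota_\tau(a)$.}

We make three preliminary stackings, after which Step 1 and Lemma \ref{l:decorate} still apply. By (i) and (ii) they do not affect the assertion. First stack $\sigma$, and replace it by its child adjacent to $\tau$. The apexes $s\in\sigma$ and $t\in\tau$ are now non-adjacent. So $\sigma_a$ contains $s$ but not $t$, and $\tau_a$ contains $t$ but not $s$. Stack these two facets, with new vertices $p$ and $q$. In the resulting triangulation
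$$\sigma_a=(\sigma\setminus\{a\})\cup\{p\},\qquad \tau_a=(\tau\setminus\{a\})\cup\{q\},$$
and neither $pt$ nor $qs$ is an edge.

Apply Lemma \ref{l:decorate} with $A=\sigma\cup\tau\cup\{p,q\}$ and $\mathcal A=\{\sigma,\tau,\sigma_a,\tau_a\}$. Its hypothesis holds: the vertex $a$ lies in only two facets of $\mathcal A$, and every other vertex of $A$ lies in at least two children of one of the two facets just stacked. By Proposition \ref{p:stack}, the images of the facets in $\mathcal A$ do not change.

Now flip $\sigma,\tau$ and $\sigma^*,\tau^*$. By Proposition \ref{p:flip} we get a matched pair, and the new facet $\nu=(\sigma\cup\tau)\setminus\{a\}$ corresponds to a new facet
$$\nu^*=(\sigma^*\cup\tau^*)\setminus\{b\},\qquad b\in\sigma^*\cap\tau^*.$$
The vertices of $A$ are still $6$-labelled. The facet $\nu$ is adjacent to $\sigma_a$, with apexes $t,p$, and to $\tau_a$, with apexes $s,q$. So Proposition \ref{p:flip} applies again, and shows that $\nu^*$ is adjacent to $(\sigma_a)^*$ and to $(\tau_a)^*$.

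Each of these two old facets therefore contains $\sigma^*\setminus\{b\}$ or $\tau^*\setminus\{b\}$. Now $(\sigma_a)^*$ is a neighbour of $\sigma^*$ other than $\tau^*$, so it contains the apex of $\sigma^*$. It cannot also contain the apex of $\tau^*$, since the two were not adjacent before the flip. Hence it contains $\sigma^*\setminus\{b\}$, that is, $\iota_\sigma(a)=b$. In the same way $\iota_\tau(a)=b$.

\smallskip
\emph{Step 3.} The facets containing a vertex $v$ of $X$ are connected by adjacency. By Step 2, the maps $\iota_\sigma$ therefore combine into a simplicial map $\iota\colon X\to Y$, which is bijective on facets. The images of the facets containing $v$ form a set which is closed under crossing ridges through $\iota(v)$. So they are all the facets containing $\iota(v)$. If $\iota(v)=\iota(v')$, then $v$ and $v'$ lie in the same facets, and $v=v'$ because each $\iota_\sigma$ is injective. Thus $\iota$ is an isomorphism.
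\end{proof}

Sparse triangulations exist by Lemma \ref{l:sparse}, so we already know that $M$ and $N$ are homeomorphic. The last proposition completes the proof of Theorem \ref{t:main}.

\begin{prop}\label{p:all}
We have $\varphi(T)\cong T$ for every $T$.
\end{prop}
\begin{proof}
Identify $N$ with $M$. Let $\mathcal S\subset\PG(M)$ consist of the complexes $T$ such that both $\varphi$ and $\varphi^{-1}$ take every node with underlying complex $T$ to a node with underlying complex $T$. By Proposition \ref{p:sparse}, $\mathcal S$ contains all sparse complexes.

Suppose that $Z\in\mathcal S$ has exactly one lower neighbour $T$ outside $\mathcal S$. Any node $x$ with underlying complex $T$ has an upper neighbour with underlying complex $Z$. By Theorem \ref{t:types}, the complex $T'$ underlying $\varphi(x)$ is then a lower neighbour of $Z$. If $T'\not\cong T$, then $T'\in\mathcal S$, and applying $\varphi^{-1}$ gives $T'\cong T$ after all. The same holds with $\varphi$ and $\varphi^{-1}$ exchanged, so $T\in\mathcal S$, a contradiction. Proposition \ref{p:descent} now applies.
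\end{proof}

As for Reidemeister graphs \cite{BC}, a finite part of the graph is enough. Let $B_R(T)$ be the ball of radius $R$ about $T$ in its Pachner graph, regarded as a rooted graph.

\begin{cor}\label{c:ball}
For every triangulation $T$ of a $d$-manifold there is an $R$ with the following property. If $S$ is a triangulation of any $d$-manifold and $B_R(S)$ is isomorphic to $B_R(T)$, then $S\cong T$.
\end{cor}
\begin{proof}
We first bound $n=n(S)$ in terms of $|B_2(S)|$. Assume that $n>8(d+1)$, and fix a complex $Z$ of the form $S+\tau+\tau'$, with $\tau,\tau'$ distinct facets of $S$. A pair of adjacent facets of $Z$ contains at most two leaves, and a leaf lies in at most $(d+1)^2$ such pairs. So we can choose three pairs of adjacent facets, no two of which share a leaf.

For each $\{\tau,\tau'\}$ with $S+\tau+\tau'\cong Z$, choose an isomorphism $Z\to S+\tau+\tau'$. It takes one of our three pairs to a pair avoiding both new vertices, that is, to two adjacent facets of $S$. There are at most $3(d+1)!\,n$ possibilities for this pair together with the restriction of the isomorphism to it. By Lemma \ref{l:frame}, these data determine $\{\tau,\tau'\}$. Hence $|B_2(S)|\ge(n-1)/(6(d+1)!)$.

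So only finitely many $S$ have $B_2(S)$ isomorphic to $B_2(T)$. If one of them had $B_R(S)$ isomorphic to $B_R(T)$ for all $R$, K\"onig's lemma would give an isomorphism of Pachner graphs taking $S$ to $T$. Then $S\cong T$ by Theorem \ref{t:main}.
\end{proof}

\section{The marked Pachner graph}\label{s:marked}

We now know that an isomorphism of marked graphs preserves the underlying complexes. It remains to see that it changes all markings in the same way.

\begin{proof}[Proof of Theorem \ref{t:marked}]
By Proposition \ref{p:all}, we may assume that $N=M$, and $\varphi$ preserves underlying complexes. A pinned triangulation $X$ has no non-trivial automorphisms. So there is a unique $F_X\in\Mod(M)$ with $\varphi(X)\equiv F_X\cdot X$. This already gives the uniqueness in the theorem.

The upper neighbours of $F_X\cdot X$ are pairwise non-isomorphic, so $\varphi(X+\rho)\equiv F_X\cdot(X+\rho)$ for every $\rho$. Therefore
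\begin{equation}\label{e:const}
\text{$F_X$ is constant along any sequence of stackings through pinned nodes.}
\end{equation}

Let $X$ and $X'$ be stable extensions of a marked triangulation $T$, each by at most $m$ stackings. By Lemma \ref{l:sparse}, there is a chain $c$ such that $T+c$ is $(2m+4)$-sparse. Let $Z$ be the extension of $T$ obtained by performing all stackings which occur in $X$ or in $c$. Then $Z$ is reached from $X$ by a chain, and from $T+c$ by at most $m$ stackings. Both sequences pass only through pinned nodes. By \eqref{e:const} we get $F_X=F_{T+c}$, and likewise $F_{X'}=F_{T+c}$. So all stable extensions of $T$ give the same element, which we call $F(T)$. Clearly $F(T+\sigma)=F(T)$.

Consider next a move from $T$ to $T'$ of type $1\le i\le d-1$, which replaces $\alpha*\partial\beta$ by $\partial\alpha*\beta$. The set $K=\alpha\cup\beta$ is a frame of both $T$ and $T'$. Each vertex $v\in K$ lies in a facet common to both: start from a facet containing $\alpha\cup\{v\}$, and cross a ridge omitting a vertex of $\alpha$ other than $v$. Attach the same combs to $T$ and $T'$ inside such facets. By Lemma \ref{l:stable} and (P2), we obtain stable extensions $X$ and $X'$ which are related by the same move, and in which the vertices of $K$ are $6$-labelled.

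Suppose that some move on $X$ gives a complex $W\cong X'$. It has type $i$, by (P1). The isomorphism fixes $K$, so $\alpha$ is not a face of $W$, and the move must be the given one. Thus $F_X\cdot X'$ is the only neighbour of $F_X\cdot X$ with underlying complex $X'$. It follows that $F_{X'}=F_X$, that is, $F(T')=F(T)$.

By Proposition \ref{p:connected}, $F(T)$ is independent of $T$. Composing $\varphi$ with the inverse of this mapping class, we may assume that $\varphi$ fixes every stable node.

Let $X$ be sparse, with frame $K$. Attach combs at the vertices of $K$ as in Lemma \ref{l:stable}, in decreasing order of degree and with decreasing lengths. Each vertex gains at most $(d+3)(2d+1)$ neighbours from the combs at other vertices, so the vertices of $K$ stay $4$-labelled throughout. We thus reach a stable node through pinned ones, and \eqref{e:const} shows that $\varphi$ fixes $X$.

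Finally, $\varphi$ permutes the lower neighbours of any fixed node, so it cannot move exactly one of them. By Proposition \ref{p:descent}, $\varphi$ is the identity.
\end{proof}

The proof of Theorem \ref{t:types} uses stackings, together with the fact that a simplicial complex with a bounded number of vertices admits a bounded number of moves. This suggests the first of the following questions.

\begin{ques}\label{q:general}
Do Theorems \ref{t:main} and \ref{t:marked} hold for generalised triangulations? In particular, is a closed $3$-manifold determined by the graph of $2$--$3$ moves on its one-vertex triangulations?
\end{ques}

\begin{ques}
How fast does the radius in Corollary \ref{c:ball} grow with $n(T)$?
\end{ques}

\begin{ques}
Is every injective graph map $\MG(M)\to\MG(M)$ induced by a homeomorphism, as happens for flip graphs of surfaces \cite{AKP}?
\end{ques}

\begin{thebibliography}{99}
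\bibitem{AKP} J. Aramayona, T. Koberda and H. Parlier, \emph{Injective maps between flip graphs}, Ann. Inst. Fourier 65 (2015); arXiv:1409.7046.
\bibitem{AS} J. Aramayona and J. Souto, \emph{Automorphisms of the graph of free splittings}, Michigan Math. J. 60 (2011).
\bibitem{BC} A. Barbensi and D. Celoria, \emph{The Reidemeister graph is a complete knot invariant}, Algebr. Geom. Topol. 20 (2020); arXiv:1801.03313.
\bibitem{BlM} R. Blind and P. Mani-Levitska, \emph{Puzzles and polytope isomorphisms}, Aequationes Math. 34 (1987).
\bibitem{BM} T. Brendle and D. Margalit, \emph{Normal subgroups of mapping class groups and the metaconjecture of Ivanov}, J. Amer. Math. Soc. 32 (2019); arXiv:1710.08929.
\bibitem{Bu} B. A. Burton, \emph{The Pachner graph and the simplification of 3-sphere triangulations}, Proc. 27th Symposium on Computational Geometry (2011); arXiv:1011.4169.
\bibitem{Ca} M. R. Casali, \emph{A note on bistellar operations on PL-manifolds with boundary}, Geom. Dedicata 56 (1995).
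\bibitem{CD} C. Ceballos and J. Doolittle, \emph{Subword complexes and Kalai's conjecture on reconstruction of spheres}, preprint (2022).
\bibitem{CHHH} F. Costantino, Y.-H. He, E. Heyes and E. Hirst, \emph{Learning 3-manifold triangulations}, J. Phys. A 58 (2025), 095201.
\bibitem{Iv97} N. V. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), no. 14.
\bibitem{Iv06} N. V. Ivanov, \emph{Fifteen problems about the mapping class groups}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.
\bibitem{JV} M. Juhnke-Kubitzke and L. Venturello, \emph{Balanced shellings and moves on balanced manifolds}, arXiv:1804.06270.
\bibitem{KP} M. Korkmaz and A. Papadopoulos, \emph{On the ideal triangulation graph of a punctured surface}, Ann. Inst. Fourier 62 (2012).
\bibitem{Li} W. B. R. Lickorish, \emph{Simplicial moves on complexes and manifolds}, Geom. Topol. Monogr. 2 (1999); arXiv:math/9911256.
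\bibitem{Pa} U. Pachner, \emph{P.L. homeomorphic manifolds are equivalent by elementary shellings}, European J. Combin. 12 (1991).
\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.
\bibitem{Ya} Y. Yang, \emph{Reconstructing a shellable sphere from its facet-ridge graph}, arXiv:2401.04220.
\end{thebibliography}

\end{document}
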